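\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\DeclareMathOperator{\sch}{sc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Real Weierstrass points of real curves]{Real curves with almost cubically many real Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general curve of genus $g$ has $g^3-g$ Weierstrass points. For every large $g$ we construct a real curve of genus $g$ whose Weierstrass points are all simple, and on which at least a constant times $g^3/(\log g)^2$ of them are real. The maximal number of real Weierstrass points in genus $g$ is therefore $g^{3-o(1)}$.

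The proof uses a deformation with $N$ parameters that creates of the order of $N^2$ real inflection points near each of many ramification points of a cyclic cover at once. We realize it by limits of canonical series, by arranging the nodes of a singular curve so that they carry out a fast Fourier transform.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Pl\"ucker's formula counts the inflection points of a linear series over $\C$, but says little about how many of them can be {\it real}. In 1876 Klein \cite{K} found that at most a third of the flexes of a smooth real plane curve are real, and that this bound is attained. Brugall\'e and L\'opez de Medrano \cite{BL} later showed that Viro's patchworking produces curves attaining it. The intrinsic form of the question concerns the canonical series, whose inflection points are the {\it Weierstrass points}. Let $W_\R(g)$ be the largest number of distinct real Weierstrass points on a smooth real curve of genus $g\geq2$. Then $W_\R(g)\leq g^3-g$. We have $W_\R(2)=6$, and Klein's theorem gives $W_\R(3)=8$.

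\medskip
Garay L\'opez \cite{G} used patchworking to prove that $W_\R(4)\geq30$. Biswas, Cotterill and Garay L\'opez \cite{BCG} took up the problem in arbitrary genus, for the multiples of the $g^1_2$ on a hyperelliptic curve; see also \cite{CG}. For the canonical series of such a curve $X$, with $n(X)$ real components, the real inflectionary weight is $g(g-1)n(X)$, but it is carried by only $2n(X)$ points. The usual degenerations suggest quadratic growth for $W_\R(g)$. On a general chain of $g$ real elliptic curves, the limit Weierstrass points on each component lie in a coset of the $g$-torsion, and so at most $2g$ of them are real. On a metric graph with finite Weierstrass locus, the Weierstrass divisor tropicalizes to $g$ times a divisor of degree $g^2-1$ \cite{AGR}. We know of no earlier construction giving more than $O(g^2)$ distinct real Weierstrass points.

\medskip
In this paper we show that the trivial cubic bound is nevertheless correct, up to a logarithmic factor.

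\begin{theorem}\label{main}
There are absolute constants $\alpha,h_0>0$ with the following property. Let $g$ and $\nu$ be positive integers for which $h:=g+1-\nu\geq h_0$. Then there is a smooth real curve of genus $g$ with exactly $\nu$ real components and $g^3-g$ distinct Weierstrass points, at least $\alpha h^3/(\log h)^2$ of which are real. In particular, for $g\geq h_0$,
\[
\alpha\,\frac{g^3}{(\log g)^2}\,\leq\, W_\R(g)\,\leq\, g^3-g,
\]
and the lower bound holds already for curves with connected real part.
\end{theorem}

The logarithm has a computational origin. Let $L(N)$ be the least number of gates in a complex linear circuit that computes the discrete Fourier transform of length $N$. The algorithm of Cooley and Tukey \cite{CT} gives $L(N)\leq N\log_2N$ when $N$ is a power of two. We deduce Theorem~\ref{main} from the following statement.

\begin{theorem}\label{fourier}
There are absolute constants $\alpha_1,M_0>0$ with the following property. Let $g$ and $\nu$ be positive integers, let $N\geq M_0$ be an integer, let $d\geq3$ be odd, and suppose that
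\[
M_0\,(L(N)+N+d)\,\leq\, g+1-\nu .
\]
Then there is a smooth real curve of genus $g$ with exactly $\nu$ real components and $g^3-g$ distinct Weierstrass points, at least $\alpha_1dN^2$ of which are real.
\end{theorem}

A curve has only $3g-3$ moduli, so the same parameters must create real points in many places. We work on a cyclic cover $C:y^4=f(x)$ with $\deg f=d$, and we couple two of its eigenspaces of differentials by a differential operator $c(x\,\tfrac{d}{dx})$, where $c$ is a polynomial. In {\bf Proposition~\ref{local}} we choose $c$ so that, near one ramification point, the Wronskian has $\gg N$ real zeros on each of $\gg N$ different scales. In the coordinate $\log x$ the operator has constant coefficients. The same $c$ therefore works at about $d/2$ ramification points simultaneously ({\bf Lemma~\ref{everywhere}}).

\medskip
It remains to show that this linear series is a limit of {\it canonical} series. {\bf Proposition~\ref{circuit}} gives a general criterion: a space of principal parts generated by a linear circuit with $s$ gates occurs in such a limit, provided we also allow arbitrary poles at infinity of order proportional to $s$ and to the size of the data. For our series the circuit consists essentially of two Fourier transforms.

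\medskip
Several ideas come from elsewhere. Producing real zeros one scale at a time is the principle of patchworking, and it is used for Schubert problems and Wronskians in \cite{So} and \cite{EG}. The two operators that we alternate in Proposition~\ref{local} are modelled on the recursive generation of the Adler--Moser polynomials \cite{AM}. The study of Weierstrass points through limits of canonical series follows \cite{EH} and \cite{EM}, and encoding a computation in a degenerate variety is in the spirit of Mn\"ev's universality theorem and of \cite{V}.

\medskip
The paper is arranged as follows. Section~\ref{facts} fixes notation and recalls how real nodal curves are smoothed. In Section~\ref{wronskians} we study real zeros of Wronskians of polynomials. In Section~\ref{specialization} we construct limits of canonical series from circuits. Finally, in Section~\ref{construction} we combine the two and prove the theorems.

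\section{Basic facts and conventions}\label{facts}

A {\it real curve} is a connected complex projective curve with an anti-holomorphic involution. The involution acts on points, divisors, functions and differentials; we denote the action by a bar, and call the invariant objects {\it real}. A Weierstrass point is {\it simple} if it has weight one. The Weierstrass points of a general complex curve are all simple; see for instance \cite{EH}.

\medskip
For finite-dimensional spaces of holomorphic functions or differentials, $V_i\to V$ means that suitable bases of the $V_i$ converge locally uniformly to a basis of $V$. If the spaces are real, the bases may be taken real. A {\it sign change} of a real space $V$ is a real zero of odd order of its Wronskian. Sign changes are unaffected by real changes of coordinate, and by multiplication of $V$ by a nowhere vanishing real holomorphic function. We will use repeatedly that they are {\it stable}: if $V_i\to V$ are real spaces and $V$ has at least $k$ sign changes in an open real interval, then so does $V_i$ for large $i$.

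\begin{lemma}\label{smoothing}
Let $Y$ be an irreducible real nodal curve of arithmetic genus $g\geq2$, whose real part consists of one connected component of dimension one and $e$ isolated points. Suppose that $H^0(Y,\omega_Y)$ has at least $k$ sign changes in the smooth locus of $Y$. Then there is a smooth real curve of genus $g$ with $e+1$ real components, whose Weierstrass points are simple and include at least $k$ real points.
\end{lemma}

\begin{proof}
The Kuranishi family of $Y$ has a real structure and a smooth base, on which the smoothing parameters of the nodes are part of a conjugation-equivariant coordinate system \cite{Se}. The parameters of the real nodes are real, and we are free to choose their signs. At each isolated real point, choose the sign that creates an oval. At the nodes with two real branches, choose the signs so that the one-dimensional component is resolved into as few circles as possible. There is then just one circle. Otherwise, by connectedness, two different circles would pass through the neighbourhood of some node, and changing the sign there would merge them.

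We obtain an open subset $\mc{B}$ of the real part of the base, with the origin in its closure, over which the fibres are smooth with $e+1$ real components. A real basis of $H^0(Y,\omega_Y)$ extends to a real frame of the Hodge bundle, and the family is a product near each smooth real point of $Y$. By stability, the fibres over points of $\mc{B}$ near the origin have at least $k$ real Weierstrass points. The smooth fibres with a non-simple Weierstrass point are parametrized by a nowhere dense complex analytic subset, which contains no open subset of $\mc{B}$.
\end{proof}

Now let $C$ be a smooth curve. For an effective divisor $D$ put
\[
H(D):=H^0(C,K_C(D)).
\]
For $p\neq q$, let $\eta(p,q)\in H(p+q)$ have residues $1$ at $p$ and $-1$ at $q$; it is unique modulo $H(0)$. If $Y$ is obtained from $C$ by identifying disjoint pairs $(p_j,q_j)$, then
\[
H^0(Y,\omega_Y)=H(0)+\langle\eta(p_j,q_j)\rangle_j .
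\]
We need two standard continuity properties, in which convergence is taken away from the limiting poles.
\begin{enumerate}
\item[(a)] For $D$ of fixed positive degree, $H(D)$ has constant dimension and depends continuously on $D$.
\item[(b)] Fix disjoint coordinate discs. Principal parts in these discs with total residue zero are those of a meromorphic differential, unique modulo $H(0)$. It may be chosen to depend linearly on the principal parts, and continuously for uniform convergence near the boundary circles.
\end{enumerate}

\medskip
A {\it linear circuit} with $k$ inputs and $s$ gates is a sequence of variables $X_1,\dots,X_{k+s}$ subject to equations
\begin{equation}\label{gates}
X_l=a_lX_{l'}+b_lX_{l''}\qquad(k<l\leq k+s,\quad l',l''<l),
\end{equation}
with constants $a_l,b_l$. It {\it computes} a linear map of $(X_1,\dots,X_k)$ if every coordinate of that map equals one of the $X_i$. By separating real and imaginary parts, a complex gate can be replaced by six real ones.

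\section{Real zeros of Wronskians of polynomials}\label{wronskians}

In this section $\zeta$ is a variable, $\theta=\zeta\,d/d\zeta$, $w=\zeta^4$ and $\partial=d/dw$. We begin with the only asymptotic estimate that we need.

\begin{lemma}\label{saddle}
There are constants $\beta\in(0,1)$ and $m_0$ such that, for all integers $B>m\geq m_0$ and $r\in\{1,3\}$, the polynomial
\[
F(\zeta)=\prod_{j=0}^{m-1}(\theta-r-4j)\,(1+\zeta)^B
\]
has at least $\beta m$ distinct positive roots.
\end{lemma}

\begin{proof}
Taking $\tau^4$ as a local coordinate, we find that
\[
\operatorname*{Res}_{\tau=1}\frac{\tau^{s+3-r}\,d\tau}{(\tau^4-1)^{m+1}}=\frac14\binom{(s-r)/4}{m}.
\]
Hence $F(\zeta)$ is a nonzero real constant times
\begin{equation}\label{contour}
\frac1{2\pi i}\oint\frac{\tau^{3-r}(1+\zeta\tau)^B}{(1-\tau^4)^{m+1}}\,d\tau,
\end{equation}
where the contour bounds the sector $|\tau|\leq2$, $|\arg\tau|\leq\pi/3$. For real $\zeta$, the two straight sides together contribute $-1/\pi$ times the imaginary part of the integral from $0$ to $2e^{i\pi/3}$.

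\medskip
Let $\delta>0$ be a small absolute constant, and put
\[
\lambda=(m+1)\delta^4,\qquad \mu=\lambda/B\leq\delta^4,\qquad \tau=\delta\sigma,\qquad \zeta=4\mu v^3/\delta,\quad 1\leq v\leq2 .
\]
Then $|1+\zeta\tau|^B\leq e^{32\lambda|\sigma|}$. On the arc $|\tau|=2$ this is $e^{64(m+1)\delta^3}\leq15^{m+1}$, whereas $|1-\tau^4|\geq15$. On the straight sides,
\[
|1-\tau^4|^2=1+|\tau|^4+|\tau|^8\geq e^{|\tau|^4/6},
\]
so the integrand has modulus at most $4\exp\big(\lambda(32|\sigma|-|\sigma|^4/12)\big)$. This is at most $4$ when $|\sigma|\geq8$. Thus \eqref{contour} equals
\begin{equation}\label{reduced}
-\frac{\delta^{4-r}}{\pi}\,\im\int_0^{8e^{i\pi/3}}\sigma^{3-r}e^{\lambda\Phi(\sigma)}\,d\sigma+O(1),
\end{equation}
where, uniformly for $|\sigma|\leq9$,
\[
\Phi(\sigma)=\mu^{-1}\log(1+4\mu v^3\sigma)-\delta^{-4}\log(1-\delta^4\sigma^4)=4v^3\sigma+\sigma^4+O(\delta^4).
\]

The polynomial $4v^3\sigma+\sigma^4$ has a nondegenerate critical point at $ve^{i\pi/3}$, with critical value $3v^4e^{i\pi/3}$. On the ray $\sigma=te^{i\pi/3}$ its real part is $2v^3t-t^4/2$, which has a unique and nondegenerate maximum at $t=v$. So for small $\delta$ the function $\Phi$ has a nondegenerate critical point $\sigma_*=ve^{i\pi/3}+O(\delta^4)$, continuous in $v$. Along the broken line from $0$ through $\sigma_*$ to $8e^{i\pi/3}$, the difference $\re\Phi(\sigma_*)-\re\Phi(\sigma)$ is at least a positive absolute constant times $|\sigma-\sigma_*|^2$. We fix such a $\delta$, so small that in addition $\re\Phi(\sigma_*)\geq1$ and that $\im\Phi(\sigma_*)$ is larger by at least $38$ at $v=2$ than at $v=1$.

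Laplace's method along the broken line shows that the integral in \eqref{reduced} is
\[
\lambda^{-1/2}e^{\lambda\Phi(\sigma_*)}\Big(\sigma_*^{3-r}\sqrt{-2\pi/\Phi''(\sigma_*)}+o(1)\Big)
\]
as $m\to\infty$, uniformly in $v$ and $B$. The leading term in the parentheses is continuous in $v$ and bounded away from zero, and its argument is bounded. The term $O(1)$ in \eqref{reduced} is exponentially smaller. As $v$ runs over $[1,2]$, the polynomial $F$ therefore changes sign at least $38\lambda/\pi-O(1)$ times. We may take $\beta=\delta^4$.
\end{proof}

Let $P_a$ denote the space of real polynomials in $w$ of degree less than $a$. We identify pairs $(p,q)\in\R[w]^2$ with even polynomials in $\zeta$ by
\[
(p,q)\longleftrightarrow p(\zeta^4)+\zeta^2q(\zeta^4),
\]
and we set $U_{a,b}=P_a\times P_b$. For a finite-dimensional subspace $U\subset\R[w]^2$, let $\sch_\ell(U)$ be the number of sign changes in $(0,\infty)$ of
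\[
U\oplus\langle\zeta,\zeta^3,\dots,\zeta^{2\ell-1}\rangle .
\]
We will use the operators
\[
\ms{E}_\gamma(p,q)=(p+\gamma q,\,q),\qquad \ms{F}_\gamma(p,q)=(p,\,q+\gamma\,\partial p),\qquad \ms{M}_\kappa(p,q)=(p,\,\kappa q).
\]

\begin{lemma}\label{onescale}
If $a\geq0$, $b-a\geq m_0$ and $\ell\geq2b$, then
\[
\sch_\ell(\ms{E}_1U_{a,b})\,\geq\,\beta(b-a)-(\ell/2-b)-3 .
\]
\end{lemma}

\begin{proof}
The space in question is $V=P_a+(1+\zeta^2)P_b+\langle\zeta,\dots,\zeta^{2\ell-1}\rangle$, of dimension $n=a+b+\ell$. Put $B=2\ell+1$ and
\[
S=\{4j:0\leq j\leq b\}\cup\{4j+2:0\leq j<a\}\cup\{2j+1:0\leq j\leq\ell\}.
\]
This is a subset of $\{0,\dots,B\}$ with $n+2$ elements. Comparing dimensions, we see that $(\zeta^2-1)V$ is the subspace of $\langle\zeta^s:s\in S\rangle$ cut out by vanishing at $1$ and at $-1$. Up to a nonzero constant and a power of $\zeta$, its Wronskian is thus the determinant with columns indexed by $s\in S$ and rows
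\[
(s^i\zeta^s)_s\quad(0\leq i<n),\qquad (1)_s,\qquad ((-1)^s)_s .
\]
Divide column $s$ by $\zeta^s$, and set $u=1/\zeta$ and $P(t)=\prod_{s\in S}(t-s)$. The kernel of the first $n$ rows is now spanned by $(1/P'(s))_s$ and $(s/P'(s))_s$. Pairing these two vectors with the last two rows shows that the determinant is a nonzero constant times
\begin{equation}\label{ratio}
u\,\psi(u)^2\,\frac{d}{du}\frac{\psi(-u)}{\psi(u)},\qquad\text{where}\quad\psi(u)=\sum_{s\in S}\frac{u^s}{P'(s)} .
\end{equation}
For $u>0$, the number $\psi(u)$ is a divided difference of the function $s\mapsto u^s$, so it is nonzero unless $u=1$. Suppose that $\psi(-u)$ has $R$ distinct positive roots. Between any two consecutive roots in $(0,1)$, or in $(1,\infty)$, the function \eqref{ratio} changes sign. Hence $V$ has at least $R-3$ positive sign changes.

\medskip
To estimate $R$, let $S^c=\{0,\dots,B\}\setminus S$. For $s\in S$ we have
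\[
\frac1{P'(s)}=\frac{(-1)^{B-s}}{B!}\binom Bs\prod_{k\in S^c}(s-k),
\]
and the right-hand side vanishes for $s\in S^c$. Replacing $s$ by $B-s$ gives
\[
B!\,\zeta^B\psi(-1/\zeta)=\pm\prod_{k\in S^c}\big(\theta-(B-k)\big)\,(1+\zeta)^B .
\]
The set $S^c$ has $m=\lceil\ell/2\rceil-a\geq b-a$ elements congruent to $2$ modulo $4$. For these, $B-k$ runs through $r,r+4,\dots,r+4(m-1)$, with $r\in\{1,3\}$. They produce the polynomial $F$ of Lemma~\ref{saddle}. There are $\lfloor\ell/2\rfloor-b$ other elements. By Rolle's theorem, each of the corresponding factors $\theta-j=\zeta^{j+1}\frac{d}{d\zeta}\zeta^{-j}$ lowers the number of distinct positive roots by at most one. So $R\geq\beta(b-a)-(\ell/2-b)$.
\end{proof}

We now stack many copies of this picture on different scales.

\begin{prop}\label{local}
There are absolute constants $\beta_1,N_0>0$ with the following property. Let $a\geq0$, $N\geq N_0$, $b=a+N$ and $2b\leq\ell\leq2b+3$, and let $\mc{K}$ be a finite set of positive numbers. Then there is a real polynomial $c$ such that, for every $\kappa\in\mc{K}$,
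\[
\sch_\ell\big(\{(p+c(\partial)q,\ \kappa q)\,:\,p\in P_a,\ q\in P_b\}\big)\,\geq\,\beta_1N^2 .
\]
\end{prop}

\begin{proof}
Put $J=\lfloor\beta N/8\rfloor$ and $U_t=U_{a+t,b-t}$. If $N_0$ is large, Lemma~\ref{onescale} gives
\begin{equation}\label{eachscale}
\sch_\ell(\ms{E}_1U_t)\geq\beta N-3t-5\geq\beta N/2\qquad(0\leq t\leq J).
\end{equation}
Let $\mc{G}$ be the group generated by the $\ms{E}_\gamma$ and $\ms{F}_\gamma$ with $\gamma\in\R$. It preserves $P_k\times P_k$ for every $k$. We show, by descending induction on $t$, that there is $\ms{G}_t\in\mc{G}$ with
\begin{equation}\label{induction}
\sch_\ell(\ms{M}_\kappa\ms{G}_tU_t)\geq(J-t)\,\beta N/2\qquad\text{for all }\kappa\in\mc{K}.
\end{equation}
For $t=J$ take the identity. Suppose that $\ms{G}_{t+1}$ has been found. As $\gamma\to\infty$,
\begin{equation}\label{limits}
\ms{E}_\gamma U_t\to U_{b-t,a+t}\qquad\text{and}\qquad \ms{F}_\gamma U_{b-t,a+t}\to U_{t+1}.
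\end{equation}
Indeed, the first space is spanned by $U_{a+t,a+t}$ and the vectors $(w^j,w^j/\gamma)$ with $a+t\leq j<b-t$. The second is spanned by $U_{a+t+1,a+t}$ and the vectors $(w^j/\gamma,jw^{j-1})$ with $a+t<j<b-t$.

By the second limit and stability, we can fix $\gamma'$ and $R$ such that, with $\ms{G}'=\ms{G}_{t+1}\ms{F}_{\gamma'}$, each $\ms{M}_\kappa\ms{G}'U_{b-t,a+t}$ gives at least $(J-t-1)\beta N/2$ sign changes in $(0,R)$. By the first limit, the same holds for $\ms{M}_\kappa\ms{G}'\ms{E}_\gamma U_t$ for all large $\gamma$.

Let $\ms{Z}_\rho$ be the substitution $\zeta\mapsto\rho\zeta$. It preserves $U_t$ and $\langle\zeta,\dots,\zeta^{2\ell-1}\rangle$, it commutes with $\ms{M}_\kappa$, and
\[
\ms{Z}_\rho\ms{E}_\gamma\ms{Z}_\rho^{-1}=\ms{E}_{\gamma/\rho^2},\qquad \ms{Z}_\rho\ms{F}_\gamma\ms{Z}_\rho^{-1}=\ms{F}_{\gamma/\rho^2}.
\]
Take $\rho=\sqrt{\gamma/\kappa}$ and let $\gamma\to\infty$. Then $\ms{Z}_\rho\ms{G}'\ms{Z}_\rho^{-1}$ tends to the identity, so that
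\[
\ms{Z}_\rho\ms{M}_\kappa\ms{G}'\ms{E}_\gamma U_t\ \to\ \ms{M}_\kappa\ms{E}_\kappa U_t=\ms{E}_1U_t .
\]
By \eqref{eachscale}, for large $\gamma$ there are at least $\beta N/2$ further sign changes at points $\zeta$ of the order of $\rho$, and these lie beyond $R$. Since $\mc{K}$ is finite, $\ms{G}_t=\ms{G}'\ms{E}_\gamma$ satisfies \eqref{induction} for large $\gamma$.

\medskip
Finally, $\ms{G}_0$ is a $2\times2$ matrix over $\R[\partial]$ that is upper unitriangular modulo $\partial$. Write its second column as $(c_1(\partial),c_2(\partial))$. Since $c_2(0)=1$ and $\partial$ is nilpotent on $P_b$, there is a real polynomial $c$ with $c(\partial)=c_1(\partial)c_2(\partial)^{-1}$ on $P_b$. As $\ms{G}_0$ preserves $U_{a,a}$,
\[
\ms{G}_0U_0=U_{a,a}+\{(c(\partial)q,q):q\in P_b\}=\{(p+c(\partial)q,q):p\in P_a,\ q\in P_b\}.
\]
The proposition is now the case $t=0$ of \eqref{induction}.
\end{proof}

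\section{Specialization of canonical series via linear circuits}\label{specialization}

Fix an odd integer $d\geq3$. From now on $C$ is the smooth real projective curve with affine equation
\[
y^4=f(x)=(x-1)(x-2)\cdots(x-d).
\]
It has a single point $\infty$ at infinity, where $x$ and $y$ have poles of orders $4$ and $d$. Put
\[
\varphi_r=y^{r-3}\,dx\qquad(0\leq r\leq3).
\]
The divisor of $\varphi_0$ is $(3d-5)\infty$. So the $x^j\varphi_r$ with $j\geq0$ form a basis of the differentials regular away from $\infty$, and their orders at $\infty$ are the distinct numbers $3d-5-4j-dr$. It follows that, for $a\geq d$,
\begin{equation}\label{basis}
H\big((4a-3d+1)\infty\big)=\big\langle x^j\varphi_r\,:\,0\leq r\leq3,\ 0\leq j<a-\lceil dr/4\rceil\big\rangle .
\end{equation}

\medskip
Let $I=\{1,3,\dots,d\}$ be the set of roots of $f$ at which $f'>0$. Let $\Omega\subset C$ be the union of the closed discs $\{|x-i|\leq1/4\}$, $i\in I$. Let $A$ be the sum of $\infty$ and of one real point over $x=i+\frac12$ for each $i\in I$. The divisor $A$ meets every component of $C(\R)$. In this section all divisors are supported off $\Omega$, and convergence is uniform on $\Omega$.

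\medskip
Fix an integer $e\geq0$. Consider the real nodal curves $Y$ obtained from $C$ by identifying pairs of points outside $\Omega$, and such that $Y(\R)$ consists of one component of dimension one and $e$ isolated points. We define $\mc{N}_e$ to be the closure of the set of all spaces
\[
\chi\cdot H^0(Y,\omega_Y),
\]
where $\chi$ is a real rational function on $C$ with no zeros or poles on $\Omega$. Thus $\mc{N}_e$ is closed under limits and under multiplication by such functions.

\medskip
We first show that $\mc{N}_e$ contains every space obtained from $H(D)$ by adjoining sufficiently sparse generators.

\begin{lemma}\label{sparse}
Let $E_1,\dots,E_{2k}$ be real reduced effective divisors, and let $D$ be a real divisor with
\[
D\,\geq\, A+e\cdot\infty+2\sum_jE_j .
\]
If $v_j\in H(D+E_j)$ are real differentials, linearly independent modulo $H(D)$, then $H(D)+\langle v_1,\dots,v_{2k}\rangle$ belongs to $\mc{N}_e$.
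\end{lemma}

\begin{proof}
Put $\omega_j=v_{2j-1}+iv_{2j}$, and let $F_j$ be the reduced divisor with support $E_{2j-1}\cup E_{2j}$. Our space is $H(D)+\langle\omega_j,\overline{\omega_j}\rangle_{j\leq k}$, and
\[
D=A+e\cdot\infty+2\sum_jF_j+D'
\]
with $D'$ real and effective. Move each $F_j$ slightly to a divisor $F_j'$ of non-real points, and $D'$ to a real divisor $D''$, in such a way that
\[
G=A+\sum_j\big(F_j'+\overline{F_j'}\big)+D''
\]
is reduced. By property (a) of Section~\ref{facts}, as the displacement tends to zero, $H(G+e\cdot\infty)$ tends to $H(D)$ and $\omega_j$ is a limit of differentials $\omega_j'\in H(G+e\cdot\infty+F_j')$. It is therefore enough to show that
\[
V'=H(G+e\cdot\infty)+\langle\omega_j',\overline{\omega_j'}\rangle_j
\]
belongs to $\mc{N}_e$ when the displacement is small. We use three kinds of pairs of points, depending on a small $\eps>0$, and compute limits by property (b).

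\medskip
{\it Cycles.} Write $F_j'=p_1+\dots+p_l$, choose a local coordinate $t_m$ at $p_m$, and let $\mu_m$ be the coefficient of $t_m^{-2}dt_m$ in $\omega_j'$. These coefficients are not all zero. Let $p_m^\eps$ be the point $t_m=\eps\mu_m$. We take the pairs $(p_m^\eps,p_{m+1})$, with $m$ modulo $l$, and their conjugates. Near $p_m$, the differential $\eps^{-1}\sum_m\eta(p_m^\eps,p_{m+1})$ has principal part
\[
\frac1\eps\Big(\frac1{t_m-\eps\mu_m}-\frac1{t_m}\Big)dt_m\ \longrightarrow\ \mu_m\frac{dt_m}{t_m^2}.
\]
So its limit is congruent to $\omega_j'$ modulo $H(G+e\cdot\infty)$. The first $l-1$ pairs also give the limits $\eta(p_m,p_{m+1})$, $m<l$.

\medskip
{\it A star.} We take the pairs $(p,\infty)$, where $p$ runs over the points of $A-\infty$, the points of $D''$, and the points $p_1$ and $\overline{p_1}$ of each cycle. Together with the paths $p_1,\dots,p_l$ and their conjugates, these form a spanning tree on the support of $G$. The corresponding differentials $\eta$ are a basis of $H(G)/H(0)$.

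\medskip
{\it Isolated points.} Let $t$ be a real local coordinate at $\infty$. The functions $\im z^j$, $1\leq j\leq e$, are linearly independent, so there are $z_1,\dots,z_e\in\C$ for which the matrix $(\im z_m^j)$ is invertible. We take the pairs $(t=\eps z_m,\ t=\eps\overline{z_m})$. Their principal parts are
\[
2i\sum_{j\geq1}\eps^j\im(z_m^j)\,t^{-j-1}dt,
\]
and suitable linear combinations of them tend to $t^{-2}dt,\dots,t^{-e-1}dt$. This gives a basis of $H(G+e\cdot\infty)/H(G)$.

\medskip
Hence, for small $\eps$, the differentials $\eta$ of all our pairs are linearly independent modulo $H(0)$, and the space that they span together with $H(0)$ tends to $V'$. The pairs are not yet disjoint. For fixed $\eps$, we make them so by an arbitrarily small perturbation that respects the action of conjugation on the pairs; this moves the span arbitrarily little. Identifying the pairs gives a real nodal curve $Y$. The pairs coming from $A$ connect all the components of $C(\R)$, and only the $e$ pairs of the third kind give isolated real points. So $V'\in\mc{N}_e$.
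\end{proof}

Now let $Z$ be a non-empty finite subset of $\{\xi\in\C:|\xi|<1/2\}$, invariant under conjugation. The space
\[
\mc{E}_Z=\big\langle\varphi_r/(x-\xi)\,:\,0\leq r\leq3,\ \xi\in Z\big\rangle
\]
has a real basis $o_1,\dots,o_{4|Z|}$. It consists of the $\varphi_r/(x-\xi)$ with $\xi$ real, and of the real and imaginary parts of those with $\im\xi>0$. We say that a subspace $U\subset\mc{E}_Z$ is {\it generated with $s$ gates} if, in this basis, it is spanned by the image of an injective map $\R^k\to\R^{4|Z|}$ computed by a real linear circuit with at most $s$ gates.

\begin{prop}\label{circuit}
If $U\subset\mc{E}_Z$ is generated with $s$ gates, then $H(n\cdot\infty)\oplus U$ belongs to $\mc{N}_e$ for every integer
\[
n\,\geq\, e+7s+64|Z|+2d+10 .
\]
\end{prop}

\begin{proof}
After adding unused gates, we may assume that the circuit has $s'$ gates, where $s'\in\{s,s+1\}$ and $k+s'$ is even. Write the equations \eqref{gates} as $MX=0$. The map $M:\R^{k+s'}\to\R^{s'}$ is surjective, and each of its rows has at most three nonzero entries. Assign each output coordinate to a variable $X_i$ that computes it, and let $O_i$ be the sum of the basis vectors $o_m$ assigned to $X_i$. Then $X\mapsto\sum_iX_iO_i$ is injective on $\ker M$, and the image of $\ker M$ spans $U$.

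Choose distinct real points $q_l$ of $C$ with $x(q_l)>d+1$, one for each gate, and put
\[
\chi=\prod_{\xi\in Z}(x-\xi)^{16}\prod_{i\in I}\big(x-i-\tfrac12\big),\qquad D=\dv_0(\chi)+6\sum_lq_l+n'\cdot\infty .
\]
Here $n'=n-7s'-4\deg\chi$, where $\deg\chi=16|Z|+(d+1)/2$ is the degree in $x$. By hypothesis $n'\geq e+1$. Choose real differentials $\vartheta_l\in H(D+q_l)\setminus H(D)$, and for $T>0$ set
\[
v_i=\frac{O_i}{\chi}+T\sum_lM_{li}\,\vartheta_l\qquad(1\leq i\leq k+s').
\]
The $o_m/\chi$ and the $\vartheta_l$ are linearly independent modulo $H(D)$, since $y$ takes four distinct values on each fibre over $Z$. So a relation $\sum X_iv_i\in H(D)$ forces $MX=0$ and $\sum X_iO_i=0$, and hence $X=0$.

We have $v_i\in H(D+E_i)$, where $E_i$ consists of the fibres over those $\xi$ that occur in $O_i$ and of the points $q_l$ with $M_{li}\neq0$. Each fibre lies in at most eight of the $E_i$, and each $q_l$ in at most three. Lemma~\ref{sparse} therefore shows that $H(D)+\langle v_i\rangle_i$ belongs to $\mc{N}_e$.

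\medskip
Now let $T\to\infty$. The combinations $\sum X_iv_i$ with $X\in\ker M$ span $\chi^{-1}U$ for every $T$. For $X$ in a complement of $\ker M$, the combinations $T^{-1}\sum X_iv_i$ tend to $\sum_l(MX)_l\vartheta_l$, and these limits span $\langle\vartheta_l\rangle_l$. Consequently
\[
H\Big(\dv_0(\chi)+7\sum_lq_l+n'\cdot\infty\Big)\oplus\chi^{-1}U\ \in\ \mc{N}_e .
\]
This holds for every choice of the $q_l$. Letting all of them tend to $\infty$, and then multiplying by $\chi$, we obtain $H(n\cdot\infty)\oplus U\in\mc{N}_e$.
\end{proof}

\section{Construction of real curves}\label{construction}

Let $g,\nu,N,d$ be as in Theorem~\ref{fourier}, with $M_0$ sufficiently large, and set $e=\nu-1$. Put
\[
a=\Big\lfloor\frac{g-3N}4\Big\rfloor,\qquad b=a+N,\qquad \ell=g-a-b,\qquad n=4a-3d+1 .
\]
Then $a\geq d$ and $2b\leq\ell\leq2b+3$. Put further $\ell_1=\lceil\ell/2\rceil$, $\ell_2=a$, $\ell_3=\lfloor\ell/2\rfloor$ and
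\[
s_r=\ell_r-a+\lceil dr/4\rceil\qquad(r=1,2,3),
\]
so that $0\leq s_r\leq N+d+2$. For a real polynomial $c$ we define $V_c=H(n\cdot\infty)\oplus U_c$, where
\[
\begin{split}
U_c=\ &\big\langle x^{-j}\varphi_r\,:\,1\leq r\leq3,\ 1\leq j\leq s_r\big\rangle\\
&\oplus\big\langle x^{-j}\big(x^{-s_2}\varphi_2+c(-j)\varphi_0\big)\,:\,1\leq j\leq N\big\rangle .
\end{split}
\]
Write $\widetilde\varphi_r=x^{-s_r}\varphi_r$. By \eqref{basis}, the space $V_c$ has the basis
\begin{equation}\label{Vc}
\begin{gathered}
x^j\varphi_0\quad(0\leq j<a),\qquad x^j\big(\widetilde\varphi_2+c(j)\varphi_0\big)\quad(-N\leq j<a),\\
x^j\widetilde\varphi_1\quad(0\leq j<\ell_1),\qquad x^j\widetilde\varphi_3\quad(0\leq j<\ell_3).
\end{gathered}
\end{equation}
In particular $\dim V_c=a+b+\ell=g$.

\begin{lemma}\label{canonical}
For every real polynomial $c$, the space $V_c$ belongs to $\mc{N}_e$.
\end{lemma}

\begin{proof}
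For small $\eps>0$, let $Z$ consist of the roots of $x^N-\eps^N$ and of the numbers $\eps j$ with $2\leq j\leq 1+\max_rs_r$. Put $\Pi_r=\prod_{j=2}^{s_r+1}(x-\eps j)$ and
\[
\begin{split}
U^\eps=\ &\Big\langle\frac{x^{s_r-j}}{\Pi_r}\,\varphi_r\,:\,1\leq r\leq3,\ 1\leq j\leq s_r\Big\rangle\\
&\oplus\Big\langle\frac{x^{N-j}}{x^N-\eps^N}\Big(\frac{\varphi_2}{\Pi_2}+c(-j)\varphi_0\Big)\,:\,1\leq j\leq N\Big\rangle .
\end{split}
\]
As $\eps\to0$, the displayed basis tends to that of $U_c$. So it suffices to show that $H(n\cdot\infty)\oplus U^\eps\in\mc{N}_e$.

The first summand of $U^\eps$ is spanned by the $\varphi_r/(x-\eps j)$ with $2\leq j\leq s_r+1$. These are among the basis vectors $o_m$ of $\mc{E}_Z$, and require no computation. Modulo the first summand, the combination of the last $N$ generators with real coefficients $u_1,\dots,u_N$ has the partial fraction expansion
\[
\frac1N\sum_{\xi^N=\eps^N}\bigg(\frac{1}{\Pi_2(\xi)}\Big(\sum_{j=1}^Nu_j\,\xi^{1-j}\Big)\frac{\varphi_2}{x-\xi}+\Big(\sum_{j=1}^Nc(-j)\,u_j\,\xi^{1-j}\Big)\frac{\varphi_0}{x-\xi}\bigg).
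\]
The coefficients determine the $u_j$, and they are obtained from the $u_j$ by two Fourier transforms of length $N$ and $O(N)$ multiplications by constants. Hence $U^\eps$ is generated with $O(L(N)+N)$ gates, with an absolute implied constant. Moreover
\[
|Z|\leq2N+d+2\qquad\text{and}\qquad n-e\geq(g+1-\nu)-3N-3d-2 .
\]
If $M_0$ is large enough, Proposition~\ref{circuit} applies.
\end{proof}

\begin{lemma}\label{everywhere}
There is a real polynomial $c$ for which $V_c$ has at least $\beta_1N^2$ sign changes in the interior of each of the $(d+1)/2$ discs of $\Omega$.
\end{lemma}

\begin{proof}
Let $i\in I$, and put $w=\log(x/i)$ near the point $(i,0)$. Since $f'(i)>0$, there is a real local coordinate $\zeta$ at this point with $\zeta^4=w$, equal to $y$ times a function of $w$ that is positive at $0$. Thus
\[
\widetilde\varphi_r=\zeta^ru_r(w)\,\varphi_0,
\]
with $u_r$ real analytic and $u_r(0)>0$. The number $\kappa_i=u_2(0)$ does not depend on $c$. Let $c_*$ be the polynomial given by Proposition~\ref{local} for $\mc{K}=\{\kappa_i:i\in I\}$, and take
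\[
c(t)=\rho^2c_*(\rho^4t)
\]
with $\rho>0$ small.

Divide the basis \eqref{Vc} by $\varphi_0$, and note that $c(j)x^j=c(\partial)x^j$. After the substitution $\zeta\mapsto\rho\zeta$, the space $V_c$ consists of the functions
\[
p+\big(c_*(\partial)q+\zeta^2u_2(\rho^4w)\,q\big)+\zeta\,u_1(\rho^4w)\,q_1+\zeta^3u_3(\rho^4w)\,q_3 .
\]
Here $p,q,q_1,q_3$ range over the spans of $a,b,\ell_1,\ell_3$ consecutive powers of $e^{\rho^4w}$, respectively. The span of $k$ consecutive powers, starting from the power $j_0$, has the basis
\[
e^{j_0\rho^4w}\Big(\frac{e^{\rho^4w}-1}{\rho^4}\Big)^j\qquad(0\leq j<k),
\]
which tends to $1,w,\dots,w^{k-1}$ as $\rho\to0$. So the rescaled space tends, locally uniformly in $\zeta\in\C$, to
\[
\{p+c_*(\partial)q+\kappa_i\zeta^2q\,:\,p\in P_a,\ q\in P_b\}\oplus\langle\zeta,\zeta^3,\dots,\zeta^{2\ell-1}\rangle .
\]
This space has at least $\beta_1N^2$ sign changes by the choice of $c_*$. By stability, the lemma holds in all the discs once $\rho$ is small enough.
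\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourier}]
By Lemmas~\ref{canonical} and \ref{everywhere}, some $g$-dimensional space in $\mc{N}_e$ has at least $\beta_1dN^2/2$ sign changes in the interior of $\Omega$. By stability and the definition of $\mc{N}_e$, so does $H^0(Y,\omega_Y)$ for some irreducible real nodal curve $Y$ of arithmetic genus $g$, whose real part consists of one component of dimension one and $\nu-1$ isolated points. Lemma~\ref{smoothing} gives the theorem, with $\alpha_1=\beta_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d$ be the largest odd integer with $d\leq h/(2M_0)$, and let $N$ be the largest power of two with $2N\log_2N\leq h/(2M_0)$. Since $L(N)\leq N\log_2N$, the hypotheses of Theorem~\ref{fourier} hold when $h$ is large. We have $d\gg h$ and $N\gg h/\log h$, and so $dN^2\gg h^3/(\log h)^2$.
\end{proof}

\begin{rem}
The logarithm enters only through Lemma~\ref{canonical}. Fourier circuits smaller than the classical ones have recently been announced \cite{O}, and any improved bound on $L(N)$ can be inserted in Theorem~\ref{fourier}; we have not used them. Two questions remain open. We do not know whether $W_\R(g)/g^3$ is bounded away from zero. Also, our bound is in terms of the Harnack defect $h$, and most of the nodes that encode the circuit come in conjugate pairs, so the construction says nothing about curves with the maximal number $g+1$ of real components.
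\end{rem}

\begin{thebibliography}{BCG}

\bibitem[AM]{AM} M. Adler and J. Moser, {\it On a class of polynomials connected with the Korteweg--de Vries equation}, Comm. Math. Phys. {\bf 61} (1978), 1--30.

\bibitem[AGR]{AGR} O. Amini, L. Gierczak and H. Richman, {\it Tropical Weierstrass points and Weierstrass weights}, arXiv:2303.07729.

\bibitem[BCG]{BCG} I. Biswas, E. Cotterill and C. Garay L\'opez, {\it Real inflection points of real hyperelliptic curves}, arXiv:1708.08400.

\bibitem[BL]{BL} E. Brugall\'e and L. L\'opez de Medrano, {\it Inflection points of real and tropical plane curves}, arXiv:1102.2478.

\bibitem[CT]{CT} J. W. Cooley and J. W. Tukey, {\it An algorithm for the machine calculation of complex Fourier series}, Math. Comp. {\bf 19} (1965), 297--301.

\bibitem[CG]{CG} E. Cotterill and C. Garay L\'opez, {\it Real inflection points of real linear series on an elliptic curve}, arXiv:1804.06524.

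\bibitem[EH]{EH} D. Eisenbud and J. Harris, {\it The monodromy of Weierstrass points}, Invent. Math. {\bf 90} (1987), 333--341.

\bibitem[EG]{EG} A. Eremenko and A. Gabrielov, {\it Degrees of real Wronski maps}, Discrete Comput. Geom. {\bf 28} (2002), 331--347.

\bibitem[EM]{EM} E. Esteves and N. Medeiros, {\it Limit canonical systems on curves with two components}, Invent. Math. {\bf 149} (2002), 267--338.

\bibitem[G]{G} C. Garay L\'opez, {\it Tropical intersection theory, and real inflection points of real algebraic curves}, Ph.D. thesis, Universit\'e Pierre et Marie Curie, 2015.

\bibitem[K]{K} F. Klein, {\it Eine neue Relation zwischen den Singularit\"aten einer algebraischen Curve}, Math. Ann. {\bf 10} (1876), 199--209.

\bibitem[O]{O} OpenAI, {\it Finite tensor savings and exact Fourier circuits}, preprint, September 2026, github.com/openai/math.

\bibitem[Se]{Se} M. Sepp\"al\"a, {\it Moduli spaces of stable real algebraic curves}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 24} (1991), 519--544.

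\bibitem[So]{So} F. Sottile, {\it The special Schubert calculus is real}, Electron. Res. Announc. Amer. Math. Soc. {\bf 5} (1999), 35--39.

\bibitem[V]{V} R. Vakil, {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006), 569--590.

\end{thebibliography}

\end{document}
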